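\documentclass[10pt]{amsart}
\usepackage[top=1.5in, bottom=1.5in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ave}[1]{\langle #1\rangle}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\M}{\mathcal M}

\begin{document}

\title[Multilinear Sparse T1 on Product Spaces]{The Multilinear Sparse T1 Theorem on Product Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A multilinear singular integral on a product space, subject to the usual $T1$ hypotheses, is dominated by a sparse form built on rectangles, with $L^\rho$ averages for any $\rho>1$. The tensor product of such a singular integral with any form that has a sparse bound with exponents below $2$ keeps that bound, up to an arbitrarily small loss in the exponents. This applies to the bilinear Hilbert transform. Coifman--Fefferman inequalities, and inequalities for several unrelated weights, follow at once.
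\end{abstract}

\maketitle

\section{Introduction}

We prove a sparse $T1$ theorem for multilinear singular integrals in several parameters. In one parameter, Lacey and Mena \cite{LM} showed that the testing conditions of David and Journ\'e \cite{DJ} lead directly to a sparse bound, from which the weighted theory can be read off. Their proof runs on stopping cubes, which have no counterpart for rectangles. We give a substitute that works for any number of parameters and any number of functions.

Let $\R^d=\R^{d_1}\times\dots\times\R^{d_n}$. A \emph{rectangle} is a product of $n$ cubes, one from each factor, and $M$ is the maximal operator over rectangles. Write $\ave f_R=|R|^{-1}\int_R f$ and $\ave f_{\rho,R}=\ave{|f|^\rho}_R^{1/\rho}$. A family $\mathcal S$ of rectangles is \emph{sparse} if there are pairwise disjoint sets $E_R\subset R$, $R\in\mathcal S$, with $|E_R|\ge\frac12|R|$. For $m\ge2$ and $\vec f=(f_1,\dots,f_m)$, put
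\[
\Lambda_{\mathcal S,\vec\rho}(\vec f)=\sum_{R\in\mathcal S}|R|\prod_{j=1}^m\ave{f_j}_{\rho_j,R},
\qquad
\M_{\vec\rho}(\vec f)=\sup_R\ \one_R\prod_{j=1}^m\ave{f_j}_{\rho_j,R}.
\]
The supremum of $\Lambda_{\mathcal S,\vec\rho}$ over sparse families is comparable to $\int\M_{\vec\rho}$, by Lemma~\ref{l:select}. Constants depend only on $m$, the dimensions, and the exponents.

An $m$-linear form $T$ has a \emph{dyadic representation} if it is an integral of the shifts and paraproducts defined in \S\ref{s:model}, against a measure of finite mass $\|T\|$. The $T1$ hypotheses are known to imply this for all multilinear bi-parameter singular integrals, and for all linear ones in any number of parameters; see Theorem~\ref{t:rep}. No paraproduct is assumed to vanish.

\begin{theorem}\label{t:T1}
Let $m\ge2$, $n\ge1$, and $\rho_1,\dots,\rho_m>1$. For all bounded compactly supported $f_1,\dots,f_m$ there is a sparse family $\mathcal S$ of rectangles so that, for every $m$-linear $n$-parameter form $T$ with a dyadic representation,
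\begin{equation}\label{e:T1}
|T(\vec f)|\le C\|T\|\,\Lambda_{\mathcal S,\vec\rho}(\vec f).
\end{equation}
The multilinear strong maximal function obeys the same bound:
\begin{equation}\label{e:max}
\int \M_{(1,\dots,1)}(f_1,\dots,f_{m-1})\,|f_m|\le C\Lambda_{\mathcal S,\vec\rho}(\vec f).
\end{equation}
\end{theorem}

The exponents cannot all be $1$, already for $m=n=2$ \cite{BCOR}. Our second theorem lets one factor be far more singular than a Calder\'on--Zygmund form. The space $\R^{d_0}$ in it may itself be a product space.

\begin{theorem}\label{t:tensor}
Let $1\le r_1,\dots,r_m<2$, and let $B$ be any $m$-linear form on the bounded compactly supported functions on $\R^{d_0}$ with $|B(\vec g)|\le\int\M_{\vec r}(\vec g)$. Let $T$ be as above, and let $\rho_j>r_j$. Then for all bounded compactly supported $f_j$ on $\R^{d_0}\times\R^d$ there is a sparse family of rectangles with
\[
|(B\otimes T)(\vec f)|\le C\|T\|\,\Lambda_{\mathcal S,\vec\rho}(\vec f).
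\]
\end{theorem}

Here $B\otimes T$ is first defined on finite sums of tensor products, and then by continuity. Culiuc, Di Plinio and Ou \cite{CDO} proved that the trilinear form $\mathrm{BHT}$ of the bilinear Hilbert transform has a sparse bound with exponents $\vec\rho$ whenever
\begin{equation}\label{e:adm}
1<\rho_j<\infty,\qquad \sum_{j=1}^3\frac1{\min(\rho_j,2)}<2 .
\end{equation}
Given such $\vec\rho$, there are $r_j<\min(\rho_j,2)$ that satisfy \eqref{e:adm} too. So $\mathrm{BHT}\otimes T$ has a sparse bound over rectangles in the entire range \eqref{e:adm}. A sparse bound for $T$ would not suffice in Theorem~\ref{t:tensor}, since $\mathrm{BHT}\otimes\mathrm{BHT}$ is unbounded \cite{MPTT}.

Both theorems come from Theorem~\ref{t:local}, which says that an unweighted, vector-valued, weak type bound for a sum of localized terms implies a sparse bound. Its proof uses (a) a labelling of rectangles by the density of each function on \emph{unions} of rectangles; (b) Parseval's identity for the Haar system; and (c) a weighted estimate for maximal Haar sums, Lemma~\ref{l:wilson}. The central step is \S\ref{s:common}. There, $m$ functions that are dense on the same union of rectangles are shown to be simultaneously dense on individual rectangles.

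The sparse bounds have these consequences.
\begin{enumerate}
\item \emph{Unrelated weights.} Let $1<p_j<\infty$ with $\sum_j1/p_j=1$. Suppose that for some $\theta>1$,
\begin{equation}\label{e:bump}
\sup_R\prod_{j=1}^m\ave{\sigma_j}_{\theta p_j',R}\le1 .
\end{equation}
Then $|T(h_1\sigma_1,\dots,h_m\sigma_m)|\lesssim\|T\|\prod_j\|h_j\|_{p_j}$, and likewise for the maximal function. No $A_\infty$ condition is needed. Indeed, choose $a_j<p_j$ so that $1/\rho_j:=1/(\theta p_j')+1/a_j<1$. H\"older's inequality gives $\M_{\vec\rho}(h_1\sigma_1,\dots,h_m\sigma_m)\le\prod_j (M|h_j|^{a_j})^{1/a_j}$, and the strong maximal theorem applies.

\item \emph{Multilinear Muckenhoupt weights.} If $\prod_j\sigma_j=1$, then \eqref{e:bump} with $\theta=1$ makes each $\sigma_j^{p_j'}$ an $A_\infty$ weight for rectangles. By the reverse H\"older inequality it holds, up to a constant, for some $\theta>1$. This recovers the weighted estimates of \cite{LMV2} for these exponents.

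\item \emph{The Coifman--Fefferman inequality.} View $T$ as an $(m-1)$-linear operator. For all $\rho>1$, $0<p<\infty$, and all $A_\infty$ weights $w$ for rectangles,
\[
\|T(f_1,\dots,f_{m-1})\|_{L^p(w)}\le C_{w}\|T\|\,\|\M_{(\rho,\dots,\rho)}(f_1,\dots,f_{m-1})\|_{L^p(w)} .
\]
For $p=1$, take $|f_m|\le w$ and $\rho_m$ so close to $1$ that $\ave w_{\rho_m,R}|R|\lesssim w(E_R)$. The other values of $p$ follow by $A_\infty$ extrapolation \cite{CMP}.

\item \emph{Weights for $\mathrm{BHT}\otimes T$.} The inequality in (1) holds for this form when $\sup_R\prod_j\ave{\sigma_j}_{q_j,R}\le1$ and the exponents $1/\rho_j=1/q_j+1/p_j$ satisfy \eqref{e:adm}. The proof is the same.
\end{enumerate}

The case $m\ge3$ is our main concern, and the obvious reductions are not available for it. One cannot estimate the functions separately, as $\int\prod_jMf_j$ is not dominated by $\int\M_{\vec\rho}$ for $\vec\rho$ near $(1,\dots,1)$, even in one parameter. Nor can one derive (1) from (2) by inserting a Muckenhoupt tuple, as Neugebauer \cite{Neu} did for two weights in one parameter. An example at the end of \S\ref{s:lemmas} shows that insertion fails for $m=n=3$.

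The $T1$ theorem on product spaces is due to Journ\'e \cite{Jou}. We use it in the dyadic form developed by Martikainen \cite{Mar}, Ou \cite{Ou}, and, for multilinear operators, in \cites{LMV1,AMV}. Multilinear multi-parameter paraproducts were bounded by Muscalu, Pipher, Tao and Thiele \cite{MPTT}. Their hybrid square and maximal functions, and their use of exceptional sets, reappear in \S\ref{s:verify}. Lebesgue space bounds for the tensor product of $\mathrm{BHT}$ with a paraproduct are due to Silva \cite{Sil} and Benea and Muscalu \cite{BM1}. Weights for the multilinear strong maximal function were studied in \cite{GLPT}, and for singular integrals by Li, Martikainen and Vuorinen \cite{LMV2}.

Barron and Pipher \cite{BP} proved bi-parameter sparse bounds in which square functions take the place of $f_1,f_2$. Barron, Conde-Alonso, Ou and Rey \cite{BCOR} showed that sparse bounds with $L^1$ averages fail for the strong maximal function and for martingale transforms, and identified the lack of stopping times as the obstacle. See Hu \cite{Hu} for the bi-parameter Hilbert transform. The idea that local estimates imply sparse bounds is familiar in one parameter, for instance from \cite{BM2}. Lemma~\ref{l:wilson} is a maximal, $n$-parameter version of inequalities of Chang, Wilson and Wolff \cite{CWW} and Wilson \cite{Wil}. Lemma~\ref{l:select} combines the selection of C\'ordoba and Fefferman \cite{CF} with the universal sparse form of \cite{LM}.

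\section{Grids and Model Forms}\label{s:model}

A \emph{grid} is a product $\mathcal D=\mathcal D_1\times\dots\times\mathcal D_n$ of dyadic grids. For $R\in\mathcal D$, let $\Delta_R$ be the tensor product of the martingale differences of its sides. We use that $\|h\|_2^2=\sum_R\|\Delta_Rh\|_2^2$, and that for $K,R\in\mathcal D$,
\begin{equation}\label{e:nest}
\Delta_R\one_K=0\quad\text{unless}\quad K\subset R .
\end{equation}
There are finitely many grids so that every rectangle lies in a rectangle of comparable measure from one of them. The strong maximal theorem gives $|\{M\one_E\ge\alpha\}|\le C_\alpha|E|$.

For a family $\mathcal A$ of rectangles, let $\sh\mathcal A$ be its union, and write $e(\mathcal A)=\sum_{K\in\mathcal A}e_K$. Given $F\ge0$, a non-negative sequence $e$ is \emph{$F$-Carleson} on $\mathcal R$ if
\[
e(\mathcal A)\le\int_{\sh\mathcal A}F\qquad\text{for all }\mathcal A\subset\mathcal R .
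\]
When $F=1$ we say \emph{Carleson}. Applying this to the level sets of a sequence $b_K\ge0$ gives
\begin{equation}\label{e:embed}
\sum_{K\in\mathcal R}e_Kb_K\le\int F\,\sup_{K\in\mathcal R} b_K\one_K .
\end{equation}

A model form is specified by a grid and the following data. The parameters are split as $\{1,\dots,n\}=P\sqcup Q$, and accordingly rectangles are written $V\times W$. A product of no factors is a point of mass one. There are sets $S_1,\dots,S_m$ of parameters such that
\begin{equation}\label{e:cover}
\text{each $i\in P$ lies in at least one $S_j$, and each $i\in Q$ in at least two.}
\end{equation}
The function $\varphi^j_R$ is a tensor product over the sides $R^i$ of $R$. Its $i$th factor is a cancellative Haar function of modulus $\one_{R^i}/|R^i|$ if $i\in S_j$, and is $\one_{R^i}/|R^i|$ otherwise. Finally there are complexities $k^j_i\ge0$ for $i\in Q$. Given $W$, let $\mathbb E_{\vec W}$ be the average over all $\vec W=(W_1,\dots,W_m)$ in which $W_j\subset W$ is a dyadic rectangle whose $i$th side is $k^j_i$ generations below that of $W$.

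\begin{defi}
A \emph{model form} is
\begin{equation}\label{e:model}
\mathsf S(\vec f)=\sum_{V,W}|V||W|\ \mathbb E_{\vec W}\ a_{V,W,\vec W}\prod_{j=1}^m\ave{f_j,\varphi^j_{V\times W_j}},
\end{equation}
where for each $W$ and $\vec W$ the sequence $V\mapsto|a_{V,W,\vec W}|^2|V|$ is Carleson. A \emph{dyadic representation} of $T$ is an identity $T(\vec f)=\int\mathsf S_\xi(\vec f)\,d\pi(\xi)$, for bounded compactly supported $f_j$. Here $\pi$ is a measure of finite mass $\|T\|$, and the $\mathsf S_\xi$ are model forms whose grids and data may vary with $\xi$.
\end{defi}

These are the shifts if $P=\emptyset$, the full paraproducts if $Q=\emptyset$, and the partial paraproducts otherwise. We will see that \eqref{e:model} converges absolutely, and is bounded on $L^m\times\dots\times L^m$ uniformly in all the data. So it is enough to have the identity on a dense class.

\begin{theorem}[\cites{Mar,LMV1,AMV} and {\cite[\S\S4--5]{Ou}}]\label{t:rep}
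Let $n=2$ and $m$ be arbitrary, or $m=2$ and $n$ be arbitrary. Let $T$ be an $m$-linear $n$-parameter singular integral form, with H\"older regular full and partial kernels. Assume the $T1$ hypotheses of these papers: weak boundedness, the mixed weak boundedness and $BMO$ conditions, and the product $BMO$ condition on the image of the constants under every partial adjoint. Then $T$ has a dyadic representation, with $\|T\|$ controlled by the constants in the hypotheses.
\end{theorem}

The measure $\pi$ there is the law of a random grid times a geometrically decaying weight on the complexities. Nothing else about $T$ is used below. When $m,n\ge3$ we do not prove a representation theorem, and Theorem~\ref{t:T1} applies to the forms that have a representation. Tensor products of the forms in Theorem~\ref{t:rep} are covered in any number of parameters, by Theorem~\ref{t:tensor}.

\section{The Proof of the Sparse Bounds}\label{s:proof}

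Fix a grid $\mathcal D$. A \emph{local form} is a collection of functionals $c_K(f_1,\dots,f_m)\ge0$, $K\in\mathcal D$, on bounded compactly supported functions, with two properties. First, $c_K$ depends only on the restrictions of the $f_j$ to $K$. Second, multiplying one $f_j$ by a constant $\lambda\ge0$ multiplies $c_K$ by $\lambda$.

\begin{defi}\label{d:type}
A local form has \emph{type $\vec s$ with constant $A$} if the following holds. Let $\mathcal R\subset\mathcal D$ be finite, let $t_1,\dots,t_m:\mathcal R\to\Z$, and let $f_{j,t}$, $t\in\Z$, be finitely many functions with
\begin{equation}\label{e:norm}
\sum_t\|f_{j,t}\|_{s_j}^{s_j}\le u,\qquad 1\le j\le m .
\end{equation}
Then there is a set $H$ with $|H|\le u/8$ and
\begin{equation}\label{e:type}
\sum_{K\in\mathcal R,\ K\not\subset H}c_K\bigl(f_{1,t_1(K)},\dots,f_{m,t_m(K)}\bigr)\le Au .
\end{equation}
\end{defi}

\begin{theorem}\label{t:local}
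Let $1\le s_j<\rho_j<\infty$. A local form of type $\vec s$ with constant $A$ satisfies
\[
\sum_{K\in\mathcal D}c_K(\vec f)\le CA\int\M_{\vec\rho}(\vec f).
\]
\end{theorem}

We prove this first, and then check that the forms in Theorems~\ref{t:T1} and~\ref{t:tensor} have the required type.

\subsection{Labels}
The next lemma takes the place of stopping cubes.

\begin{lemma}\label{l:label}
Let $\mathcal R$ be finite and $F\ge0$ bounded, with $e_K>0$ and $\int_KF>0$ for $K\in\mathcal R$. There is a partition $\mathcal R=\bigcup_{t\in\Z}\mathcal R_t$ so that
\begin{equation}\label{e:label}
2^{t-1}e\text{ is $F$-Carleson on }\mathcal R_t,\qquad\text{and}\qquad \int_{\sh\mathcal R_t}F\le2^te(\mathcal R_t).
\end{equation}
\end{lemma}

\begin{proof}
Start from a value of $t$ so negative that $2^{t-1}e$ is $F$-Carleson on $\mathcal R$. Suppose that $2^{t-1}e$ is $F$-Carleson on the family $\mathcal R'$ of rectangles not yet assigned. Let $\mathcal R_t\subset\mathcal R'$ be maximal under inclusion among the subfamilies, possibly empty, that satisfy the inequality in \eqref{e:label}. That inequality is preserved by disjoint unions of families. So no non-empty subfamily of $\mathcal R'\setminus\mathcal R_t$ satisfies it, and $2^te$ is $F$-Carleson on $\mathcal R'\setminus\mathcal R_t$. Continue with $t+1$. For large $t$ nothing remains.
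\end{proof}

Fix $\vec f$, and any finite family of rectangles on which $c_K=c_K(\vec f)$ is positive. Apply Lemma~\ref{l:label} to the sequence $c_K$, with $F=1$. This splits the family into classes, attached to distinct powers $\lambda=2^{1-t}$ of two. Let $\mathcal R$ be one class, and set $U=\sh\mathcal R$ and $e_K=c_K/\lambda$. Then
\begin{equation}\label{e:tight}
e\text{ is Carleson on }\mathcal R,\qquad \tfrac12|U|\le e(\mathcal R)\le|U| .
\end{equation}
We will show that
\begin{equation}\label{e:goal}
|U|\le C\,\bigl|\{\M_{\vec\rho}(\vec f)>\lambda/(CA)\}\bigr| .
\end{equation}
Since $c(\mathcal R)\le\lambda|U|$, summing over $\lambda\in2^{\Z}$ then proves Theorem~\ref{t:local}.

Put $F_j=|f_j|^{s_j}$. Then $\int_KF_j>0$ for $K\in\mathcal R$, because $c_K>0$. Apply Lemma~\ref{l:label} to $e$ and $F_j$, for each $j$. Let $t_j(K)$ be the resulting label of $K$, and let $U_{j,t}$ be the union of the rectangles with $t_j(K)=t$. Define
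\[
f_{j,t}=2^{-t/s_j}f_j\one_{U_{j,t}} .
\]
By \eqref{e:label}, $\sum_t\|f_{j,t}\|_{s_j}^{s_j}\le e(\mathcal R)\le|U|$. So \eqref{e:norm} holds with $u=|U|$, and we obtain a set $H$. By locality and homogeneity,
\[
\lambda e_K=2^{\sum_jt_j(K)/s_j}\,c_K\bigl(f_{1,t_1(K)},\dots,f_{m,t_m(K)}\bigr).
\]
Put $\lambda_0=\lambda/(8A)$. The rectangles inside $H$ have total $e$-mass at most $|H|\le|U|/8$. By \eqref{e:type}, the remaining rectangles with $\sum_jt_j(K)/s_j<\log_2\lambda_0$ also have mass at most $|U|/8$. Hence, by \eqref{e:tight},
\begin{equation}\label{e:B}
\mathcal B=\Bigl\{K\in\mathcal R:\ \sum_j\frac{t_j(K)}{s_j}\ge\log_2\lambda_0\Bigr\}
\qquad\text{satisfies}\qquad e(\mathcal B)\ge\tfrac14|U| .
\end{equation}

\subsection{Common Rectangles}\label{s:common}
The labels measure densities on unions. The averages over the rectangles of $\mathcal B$ themselves may be much smaller, because these rectangles can overlap heavily. We find rectangles with large averages by locating the Haar coefficients of the overlap function
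\[
N=\sum_{K\in\mathcal B}e_K\frac{\one_K}{|K|}=\sum_{\vec t}N_{\vec t}.
\]
Here $N_{\vec t}$ collects the rectangles with labels $\vec t=(t_1,\dots,t_m)$, and only vectors with $\sum_jt_j/s_j\ge\log_2\lambda_0$ occur. The function $N$ is supported in $U$, so \eqref{e:B} gives
\begin{equation}\label{e:lower}
\|N\|_2^2\ge\frac{e(\mathcal B)^2}{|U|}\ge\frac{e(\mathcal B)}4 .
\end{equation}

Let $\theta=\min_j\rho_j/s_j>1$. On the rectangles with labels $\vec t$, the sequence $2^{t_j-1}e$ is $F_j$-Carleson for every $j$. So Lemma~\ref{l:energy} gives
\begin{equation}\label{e:energy}
\sum_R\|\Delta_RN_{\vec t}\|_2^2\ \max_j\frac{2^{t_j}}{\ave{F_j}_{\theta,R}}\le C\int N_{\vec t}.
\end{equation}
We may ignore those $R$ on which some $F_j$ vanishes, since they contain no rectangle of $\mathcal R$; see \eqref{e:nest}.

Let $0<\varepsilon<1$ and $\Omega=\{\M_{\vec\rho}(\vec f)>\varepsilon\lambda_0\}$. Fix $R\not\subset\Omega$, and set $v_j=t_j-\log_2\ave{F_j}_{\theta,R}$. We have
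\[
\prod_j\ave{F_j}_{\theta,R}^{1/s_j}\le\prod_j\ave{f_j}_{\rho_j,R}\le\varepsilon\lambda_0 .
\]
So every $\vec t$ that occurs satisfies $\sum_jv_j/s_j\ge\log_2(1/\varepsilon)>0$. Put $\gamma=\sum_j1/s_j$. If $i-1<\max_jv_j\le i$ for an integer $i$, then $i\ge\gamma^{-1}\log_2(1/\varepsilon)$, and $-\gamma s_ji\le v_j\le i$ for all $j$. There are at most $Ci^m$ such vectors $\vec t$. Therefore
\[
\sum_{\vec t}2^{-\max_jv_j}\le C\sum_{i\ge\gamma^{-1}\log_2(1/\varepsilon)}i^m2^{-i}=:\eta(\varepsilon),
\]
and $\eta(\varepsilon)\to0$ as $\varepsilon\to0$. By Cauchy--Schwarz,
\[
\|\Delta_RN\|_2^2\le\eta(\varepsilon)\sum_{\vec t}2^{\max_jv_j}\|\Delta_RN_{\vec t}\|_2^2 .
\]
Sum over $R\not\subset\Omega$ and use \eqref{e:energy} to get
\begin{equation}\label{e:out}
\sum_{R\not\subset\Omega}\|\Delta_RN\|_2^2\le C\eta(\varepsilon)\,e(\mathcal B).
\end{equation}

For $R\subset\Omega$, only the rectangles $K\subset\Omega$ contribute to $\Delta_RN$, by \eqref{e:nest}. Apply Lemma~\ref{l:energy} to these rectangles, with $F=1$:
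\begin{equation}\label{e:in}
\sum_{R\subset\Omega}\|\Delta_RN\|_2^2\le C\sum_{K\in\mathcal B,\ K\subset\Omega}e_K\le C|\Omega| .
\end{equation}
Choose $\varepsilon$ so that the right side of \eqref{e:out} is at most $e(\mathcal B)/8$. Then \eqref{e:lower}, \eqref{e:out} and \eqref{e:in} give $e(\mathcal B)\le C|\Omega|$. With \eqref{e:B} this is \eqref{e:goal}, and Theorem~\ref{t:local} is proved.

\subsection{The Model Forms}\label{s:verify}
We treat $\mathsf S$ and $B\otimes\mathsf S$ together. For $\mathsf S$ alone, read $\R^{d_0}$ as a point, $B$ as the product of $m$ numbers, and $r_j=1$. Fix $r_j<s_j<\min(\rho_j,2)$. Points are written $(x,y,z)$, where $x\in\R^{d_0}$, and $y$ and $z$ are the variables in $P$ and $Q$. Pairings with $\varphi^j$ are taken in $(y,z)$, and so are functions of $x$.

Let the $f_j$ be finite sums of tensor products. Then
\begin{equation}\label{e:BS}
|(B\otimes\mathsf S)(\vec f)|\le\sum_{V,W}|V||W|\,\mathbb E_{\vec W}|a_{V,W,\vec W}|\,
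\bigl|B\bigl(\ave{f_1,\varphi^1_{V\times W_1}},\dots,\ave{f_m,\varphi^m_{V\times W_m}}\bigr)\bigr| .
\end{equation}
By hypothesis and Lemma~\ref{l:select}, each value of $B$ here is dominated by a sum of sparse forms, one for each of finitely many grids on $\R^{d_0}$. Fix one of these grids, and call the corresponding sparse families $\mathcal S(V,W,\vec W)$. Keeping these families fixed, define for $K=I\times V\times W$ and arbitrary functions $g_j$,
\[
c_K(\vec g)=|K|\ \mathbb E_{\vec W}\,|a_{V,W,\vec W}|\,\one_{\mathcal S(V,W,\vec W)}(I)\prod_{j=1}^m\bigl\langle\ave{g_j,\varphi^j_{V\times W_j}}\bigr\rangle_{r_j,I}.
\]
This is a local form, and the right side of \eqref{e:BS} is at most a constant times finitely many sums $\sum_Kc_K(\vec f)$. We show that it has type $\vec s$, with a constant independent of all the data.

Let $\mathcal R$, $t_j$, $f_{j,t}$ and $u$ be as in Definition~\ref{d:type}. Put
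\[
\beta^j_{K,W_j}=\bigl\langle\ave{f_{j,t_j(K)},\varphi^j_{V\times W_j}}\bigr\rangle_{r_j,I}
\]
for $K\in\mathcal R$, and $\beta^j_{K,W_j}=0$ otherwise.

\subsubsection*{The square functions}
For $\kappa\in\Z^{S_j}$, let $D_\kappa$ be the product of the martingale differences in the variables $S_j$, at the scales $\kappa$. Let $\mathbf M_j$ be the $L^{r_j}$ maximal operator in $x$, followed by the strong maximal operator in $(y,z)$. Let $M_Q$ be the strong maximal operator in $z$. Write $\kappa=(\kappa',\kappa'')\in\Z^{S_j\cap P}\times\Z^{S_j\cap Q}$, and set
\[
G_{j,\kappa}=\sup_t\mathbf M_j(D_\kappa f_{j,t}),\qquad
G_{j,\kappa''}=\Bigl(\sum_{\kappa'}G_{j,\kappa}^2\Bigr)^{1/2},\qquad
\Sigma_j=\Bigl(\sum_{\kappa''}(M_QG_{j,\kappa''})^2\Bigr)^{1/2}.
\]
Bound the supremum in $t$ by an $\ell^2$ sum. The Fefferman--Stein inequality in $L^{s_j}(\ell^2)$ applies to $M_Q$, and to $\mathbf M_j$ since $r_j<s_j<2$. Following it by the Littlewood--Paley inequality for $\ell^2$-valued functions, we get
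\begin{equation}\label{e:Sigma}
\|\Sigma_j\|_{s_j}^{s_j}\le C\Bigl\|\Bigl(\sum_t|f_{j,t}|^2\Bigr)^{1/2}\Bigr\|_{s_j}^{s_j}\le Cu .
\end{equation}

We claim that
\begin{equation}\label{e:Xi}
\Xi(x,y,z):=\sum_{W\ni z}\mathbb E_{\vec W}\Bigl(\sum_{V\ni y}\ \sup_{I\ni x}\ \prod_j(\beta^j_{K,W_j})^2\Bigr)^{1/2}\le\prod_j\Sigma_j(x,y,z).
\end{equation}
Let $\kappa_j=(\kappa_j',\kappa_j'')$ be the scales of $V\times W_j$ in the variables $S_j$. The function $\varphi^j_{V\times W_j}$ is fixed by $D_{\kappa_j}$, and has modulus $\one_{V\times W_j}/|V\times W_j|$. So Minkowski's inequality gives
\[
\beta^j_{K,W_j}\le G_{j,\kappa_j}(x,y,z_j)\qquad\text{for all }(x,y,z_j)\in I\times V\times W_j .
\]
By \eqref{e:cover}, a rectangle $V\ni y$ is determined by $(\kappa_1',\dots,\kappa_m')$. Hence the square root in \eqref{e:Xi} is at most $\prod_jG_{j,\kappa_j''}(x,y,z_j)$. Average over $z_j\in W_j$ and then over $\vec W$. The points $z_j$ are then independent and uniformly distributed in $W$, so the result is at most $\prod_jM_QG_{j,\kappa_j''}(x,y,z)$.

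It remains to sum over $W\ni z$, which we do one parameter of $Q$ at a time. The scales $\kappa_j''$ are fixed translates of those of $W$, and by \eqref{e:cover} at least two factors depend on each parameter. Apply Cauchy--Schwarz to two of them, and bound any others that depend on it by their $\ell^2$ norms. This proves \eqref{e:Xi}.

\subsubsection*{The exceptional set}
For a constant $A_0\ge1$, let
\[
Z=\bigcup_j\{\Sigma_j>A_0\},\qquad H=\{M\one_Z>1/8\},
\]
where $M$ acts in all the variables. By \eqref{e:Sigma}, $|H|\le C|Z|\le Cu/A_0$. Fix $A_0$ so that $|H|\le u/8$. As $s_1,s_2<2$, we also have
\begin{equation}\label{e:good}
\int_{Z^c}\Xi\le A_0^{m-2}\int_{Z^c}\Sigma_1\Sigma_2\le A_0^m\int(\Sigma_1^{s_1}+\Sigma_2^{s_2})\le Cu .
\end{equation}

Let $\chi_V(x,z)=1$ if $(x,y,z)\notin Z$ for at least half of the points $y\in V$, and $\chi_V(x,z)=0$ otherwise. If $K\not\subset H$ then $|K\cap Z|\le|K|/8$, so $\chi_V$ vanishes on at most a quarter of $I\times W$. If moreover $I\in\mathcal S(V,W,\vec W)$, with associated set $E_I$, it follows that
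\[
|I||W|\le4\int_{E_I\times W}\chi_V\,dx\,dz .
\]
For fixed $V,W,\vec W$ the sets $E_I$ are disjoint. So the left side of \eqref{e:type} is at most
\[
4\iint\sum_{W\ni z}\mathbb E_{\vec W}\sum_V|a_{V,W,\vec W}|\,|V|\,\chi_V(x,z)\sup_{I\ni x}\prod_j\beta^j_{K,W_j}\,dx\,dz .
\]
Apply Lemma~\ref{l:dual} to the sum over $V$, with $G=\{y:(x,y,z)\notin Z\}$. The display is then at most $C\int_{Z^c}\Xi$, and \eqref{e:good} gives \eqref{e:type}.

By Theorem~\ref{t:local}, the right side of \eqref{e:BS} is at most $C\int\M_{\vec\rho}(\vec f)$. When $\R^{d_0}$ is a point, this includes the convergence and boundedness of model forms asserted in \S\ref{s:model}.

\subsection{The Maximal Function}
Fix $1<s_j<\min(\rho_j,2)$. Pass to finitely many grids, restrict the supremum to finitely many rectangles, and linearize it. This reduces \eqref{e:max} to the local form
\[
c_K(\vec g)=\prod_{j<m}\ave{g_j}_{1,K}\int_{E_K}|g_m|,
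\]
where the sets $E_K\subset K$ are disjoint. In Definition~\ref{d:type}, put $\Sigma_j=\sup_tMf_{j,t}$, so that $\|\Sigma_j\|_{s_j}^{s_j}\le Cu$. Take $H=\bigcup_j\{\Sigma_j>A_0\}$, with $A_0$ a constant so large that $|H|\le u/8$. Since $s_m'>2>s_1$, the left side of \eqref{e:type} is at most
\[
A_0^{m-2}\int\min(\Sigma_1,A_0)\,\Sigma_m\le A_0^{m-2}\|\min(\Sigma_1,A_0)\|_{s_m'}\|\Sigma_m\|_{s_m}\le Cu .
\]
So Theorem~\ref{t:local} applies again.

\subsection{Conclusion}
Lowering the exponents only strengthens the theorems, so assume $\rho_j<2$. Integrating against $\pi$, we have
\[
|(B\otimes T)(\vec f)|\le C\|T\|\int\M_{\vec\rho}(\vec f)
\]
for finite sums of tensor products. Since $\sum_j1/\rho_j>1$, there are $p_j>\rho_j$ with $\sum_j1/p_j=1$. By H\"older's inequality, $\int\M_{\vec\rho}$ is bounded on $\prod_jL^{p_j}$. It is subadditive in each variable, hence continuous. So the estimate extends to all bounded compactly supported $f_j$. Lemma~\ref{l:select} supplies a sparse family, depending only on $\vec f$ and $\vec\rho$, with $\int\M_{\vec\rho}\le C\Lambda_{\mathcal S,\vec\rho}$. This proves Theorems~\ref{t:T1} and~\ref{t:tensor}.

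\section{Lemmas}\label{s:lemmas}

Three tools remain to be proved: (a) the weighted estimates for Haar sums; (b) the selection of a sparse family; and (c) a form of $H^1$--$BMO$ duality. We end with the example announced in the introduction.

\subsection*{Weighted Haar Estimates}
The averages in the maximal function below are taken without absolute values inside.

\begin{lemma}\label{l:wilson}
Let $\theta>1$, let $w\ge0$ be bounded, and let $h$ be a real finite sum of cancellative tensor Haar functions. Put $h^*=\sup_{R\in\mathcal D}|\ave h_R|\one_R$. Then
\begin{equation}\label{e:wilson}
\int(h^*)^2w\le C\sum_{R\in\mathcal D}\|\Delta_Rh\|_2^2\,\ave w_{\theta,R}.
\end{equation}
\end{lemma}

\begin{proof}
By a limiting argument we can assume that $w$ is bounded below.

\emph{One parameter, without the supremum.} Let $\nu=1/\theta$ and $\Phi(a,b)=a^2b^{-\nu}$, $b>0$. Writing $\zeta=a\dot b/b$, the second derivative of $\Phi$ in the direction $(\dot a,\dot b)$ is
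\[
b^{-\nu}\bigl(2\dot a^2-4\nu\dot a\zeta+\nu(1+\nu)\zeta^2\bigr)\ge2\,\frac{1-\nu}{1+\nu}\,b^{-\nu}\dot a^2 .
\]
For a bounded compactly supported real $g$, let $\Phi_I=\Phi(\ave g_I,\ave{w^\theta}_I)$. The average of $w^\theta$ over a child $I'$ of $I$ is at most $2^{d_1}\ave{w^\theta}_I$. So Taylor's formula gives
\[
\frac{\|\Delta_Ig\|_2^2}{\ave w_{\theta,I}}\le C\Bigl(\sum_{I'}|I'|\Phi_{I'}-|I|\Phi_I\Bigr).
\]
Sum over finitely many consecutive generations, and use Jensen's inequality in the last one. This gives $\sum_I\|\Delta_Ig\|_2^2/\ave w_{\theta,I}\le C\int g^2/w$. Now take $g=hw$, and apply Cauchy--Schwarz to $\int h^2w=\sum_I\ave{\Delta_Ih,\Delta_Ig}$. We obtain
\begin{equation}\label{e:plain}
\int h^2w\le C\sum_I\|\Delta_Ih\|_2^2\ave w_{\theta,I}.
\end{equation}

\emph{One parameter.} Let $h_k$, $0\le k\le L$, be the martingale of $h$, indexed so that $h_0=0$ and $h_L=h$. Put $\tau_0=0$, and let $\tau_{i+1}$ be the first $k>\tau_i$ with $|h_k|>2|h_{\tau_i}|$, or $\infty$ if there is none. The functions $h^{(i)}=h_{\tau_{i+1}\wedge L}-h_{\tau_i\wedge L}$ are sums of terms $\Delta_Ih$ over disjoint families of cubes. At a point where $h^*>0$, let $\tau_i$ be the last finite stopping time. Then $h^*\le2|h_{\tau_i}|\le4|h^{(i-1)}|$. Hence $(h^*)^2\le16\sum_i(h^{(i)})^2$, and \eqref{e:plain} applied to each $h^{(i)}$ gives \eqref{e:wilson}.

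\emph{Induction on $n$.} Let $x$ be the first variable and $y$ the others. Let $E_k$ be the dyadic conditional expectations in $x$, indexed so that $E_0h=0$ and $E_Lh=h$. Fix $y$, and consider the seminorm $\|g\|_y=\sup_{J\ni y}|\ave g_J|$, where $J$ runs over dyadic rectangles in the last $n-1$ variables. Then
\[
X_k(x)=\|E_kh(x,\cdot)\|_y
\]
is a non-negative submartingale, and $h^*(x,y)=\max_kX_k(x)$.

Let $Y$ be the martingale with $Y_0=0$ and increments $X_k-E_{k-1}X_k$. Then $X_k-Y_k$ is non-decreasing in $k$, so
\[
\max_kX_k\le X_L+2\max_k|Y_k| .
\]
For $I$ in generation $k-1$, the function $\Delta_IY_L$ is an orthogonal projection of $(X_k-X_{k-1})\one_I$. Also $|X_k-X_{k-1}|\le\|\Delta_Ih(x,\cdot)\|_y$ on $I$. So the one parameter case, applied to $Y_L$, yields
\[
\int(h^*)^2w\,dx\le2\int\|h(x,\cdot)\|_y^2\,w\,dx+C\sum_I\ave{w(\cdot,y)}_{\theta,I}\int\|\Delta_Ih(x,\cdot)\|_y^2\,dx .
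\]
Integrate in $y$. In the last term, apply the induction hypothesis for each $I$ and $x$, with the weight $y\mapsto\ave{w(\cdot,y)}_{\theta,I}$. Its $L^\theta$ average over $J$ is $\ave w_{\theta,I\times J}$, so this term is bounded by the right side of \eqref{e:wilson}. In the first term on the right, the induction hypothesis for each $x$ gives the bound
\[
C\sum_J\iint|\Delta_Jh(x,y)|^2\,\ave{w(x,\cdot)}_{\theta,J}\,dx\,dy .
\]
Apply \eqref{e:plain} in $x$, for each $J$ and $y$, to finish.
\end{proof}

The dual statement is the one used in \S\ref{s:common}.

\begin{lemma}\label{l:energy}
Let $F\ge0$ be bounded, and let $\mu$ be $F$-Carleson on a finite family $\mathcal R\subset\mathcal D$. Put $\phi=\sum_K\mu_K\one_K/|K|$. Then, for $\theta>1$,
\[
\sum_{R\,:\,\ave F_{\theta,R}>0}\frac{\|\Delta_R\phi\|_2^2}{\ave F_{\theta,R}}\le C\mu(\mathcal R).
\]
\end{lemma}

\begin{proof}
Let $X$ be a finite part of the sum, and let $h=\sum_R\Delta_R\phi/\ave F_{\theta,R}$, over the same rectangles. By Cauchy--Schwarz, \eqref{e:embed} and Lemma~\ref{l:wilson},
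\[
X=\ave{\phi,h}=\sum_K\mu_K\ave h_K\le\mu(\mathcal R)^{1/2}\Bigl(\int(h^*)^2F\Bigr)^{1/2}\le C\mu(\mathcal R)^{1/2}X^{1/2}.\qedhere
\]
\end{proof}

\subsection*{Sparse Selection}
The next lemma holds both for all rectangles and, with $\M_{\vec\rho}$ restricted accordingly, for those of one grid.

\begin{lemma}\label{l:select}
Every sparse family satisfies $\Lambda_{\mathcal S,\vec\rho}(\vec f)\le2\int\M_{\vec\rho}(\vec f)$. If the integral is finite, there is a finite sparse family with $\int\M_{\vec\rho}(\vec f)\le C\Lambda_{\mathcal S,\vec\rho}(\vec f)$.
\end{lemma}

\begin{proof}
The first claim follows from the disjointness of the sets $E_R$. For the second, let $\tau_R=\prod_j\ave{f_j}_{\rho_j,R}$. By monotone convergence, there is a finite family $\mathcal R$ with $\int\M_{\vec\rho}\le2\int\max_{R\in\mathcal R}\tau_R\one_R$. Go through $\mathcal R$ in order of decreasing $\tau_R$. Select $R$ if at least half of it is not covered by the rectangles already selected, and let $E_R$ be the uncovered part. The selected family $\mathcal S$ is sparse.

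Let $O_\lambda$ be the union of the selected rectangles with $\tau_R>\lambda$. Every $R\in\mathcal R$ with $\tau_R>\lambda$ lies in $\{M\one_{O_\lambda}\ge\frac12\}$. So
\[
\bigl|\bigl\{\max_{R\in\mathcal R}\tau_R\one_R>\lambda\bigr\}\bigr|\le C\sum_{R\in\mathcal S,\ \tau_R>\lambda}|R| ,
\]
and we integrate in $\lambda$.
\end{proof}

\subsection*{Duality}
This is the usual proof of product $H^1$--$BMO$ duality, carried out on a subset.

\begin{lemma}\label{l:dual}
Let $|a_V|^2|V|$ be Carleson, and let $G$ be measurable. Let $b_V\ge0$ be finitely many numbers that vanish unless $|V\cap G|\ge\frac12|V|$. Then
\[
\sum_V|a_V|\,b_V|V|\le C\int_G\Bigl(\sum_Vb_V^2\one_V\Bigr)^{1/2}.
\]
\end{lemma}

\begin{proof}
Let $\Theta=\one_G(\sum_Vb_V^2\one_V)^{1/2}$. Each $V$ with $b_V>0$ belongs to exactly one of the families
\[
\mathcal A_k=\bigl\{V:\ b_V>0,\ \ |V\cap\{\Theta>2^{k+1}\}|\le\tfrac14|V|<|V\cap\{\Theta>2^k\}|\bigr\}.
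\]
We have $|\sh\mathcal A_k|\le C|\{\Theta>2^k\}|$. At least a quarter of each $V\in\mathcal A_k$ lies in $G\cap\{\Theta\le2^{k+1}\}$, so $\sum_{V\in\mathcal A_k}b_V^2|V|\le4^{k+2}|\sh\mathcal A_k|$. By Cauchy--Schwarz, the family $\mathcal A_k$ contributes at most $C2^k|\{\Theta>2^k\}|$. Sum over $k$.
\end{proof}

\subsection*{An Example}
We show that weights satisfying \eqref{e:bump} need not lie below a Muckenhoupt tuple with controlled characteristic. Take $m=n=3$, $d_i=1$, $p_j=3$, and $1<\theta<2$, so that $q=\theta p_j'<3$.

For $0<\delta<1/4$, let $L_i$ be the box with side $[0,1]$ in direction $i$ and $[0,\delta]$ in the other two. Let $L_i^+=L_i\cap\{x_i\ge1/2\}$. Put $\sigma_j=\delta^{-1/q}$ on $\bigcup_{i\ne j}L_i^+$, and $\sigma_j=0$ elsewhere. A rectangle on which no $\sigma_j$ vanishes identically meets two of the sets $L_i^+$, and so has two sides of length at least $1/4$. Each $L_i^+$ then fills at most a fraction $4\delta$ of it. Thus \eqref{e:bump} holds, up to a constant independent of $\delta$.

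Suppose that $\tilde\sigma_j\ge\sigma_j$ and $\prod_j\tilde\sigma_j\ge1$, and let $\Gamma=\sup_R\prod_j\ave{\tilde\sigma_j}_{3/2,R}$. Testing on $L_j$ gives $\ave{\tilde\sigma_j}_{3/2,L_j}\lesssim\Gamma\delta^{2/q}$. Hence the $L^{3/2}$ average of $\tilde\sigma_j$ over $[0,\delta]^3$ is at most $C\Gamma\delta^{2/q-2/3}$. The product of these three averages is at least $1$, by Jensen's inequality. So $\Gamma\gtrsim\delta^{2/3-2/q}$, which is unbounded as $\delta\to0$.

\providecommand{\cites}[1]{\cite{#1}}
\end{document}
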